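\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\E}{\mathcal{E}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tD}{\tilde D}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\begin{document}

\title[Metrics with vanishing Gauss--Bonnet--Chern integrand]{Riemannian metrics with vanishing Gauss--Bonnet--Chern integrand}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed connected manifold of even dimension is shown to carry a Riemannian metric with identically zero Gauss--Bonnet--Chern integrand if and only if its Euler characteristic vanishes. Solutions are built on a ball and on the complement of a ball. They are joined by means of a controllability theorem for their Cauchy data, in which the total of Chern's boundary integrand plays the role that the total volume plays for volume forms.
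\end{abstract}
\maketitle

\section{Introduction}

Wallach and Warner \cite{WW} proved a converse to the Gauss--Bonnet theorem: on a closed connected oriented surface, every $2$-form with the right integral is the curvature form of a metric. This result, together with the work of Kazdan and Warner \cite{KW} surveyed in \cite{Gl}, leads one to ask what survives in dimension $n=2m\geq4$. On a surface the curvature form is affine in the conformal factor, so the problem is linear. In higher dimensions the integrand is a polynomial of degree $m$ in the curvature, and the equation is fully nonlinear and has no fixed type.

In this paper we settle the most basic instance of the question: \emph{if $\chi(M)=0$, can the integrand be made to vanish at every point?} We call a metric with this property \emph{Euler-flat}. This is also the case $\chi=0$ of Knill's question \cite{Kn} about metrics with constant integrand. The usual device of rearranging the prescribed datum by a diffeomorphism \cite{KW,Mo} is of no help here, since every diffeomorphism fixes the zero form.

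Chern \cite{Ch} showed that the integrand is exact when $\chi(M)=0$. The Euler-flat metrics we know of in the literature all come from special geometry. They include metrics with a flat local factor, and locally homogeneous metrics or nonpositively curved $4$-manifolds with $\chi=0$ (see \cite{CRW} for the latter). Existence theorems are available for the $Q$-curvature form in dimension four \cite{CC}, but that form differs from the integrand by a Weyl term and a divergence. We are not aware of a general existence result in any dimension larger than two.

We prove that there is no obstruction besides the obvious one.

\begin{theorem}\label{thm:main}
A closed connected manifold $M$ of even dimension, orientable or not, admits a smooth Riemannian metric with identically zero Gauss--Bonnet--Chern integrand if and only if $\chi(M)=0$.
\end{theorem}

Necessity is the Gauss--Bonnet--Chern theorem, and on surfaces flat metrics give sufficiency. So we assume throughout that $n=2m\geq 4$.

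It is not hard to find Euler-flat metrics on a ball and on the complement of a ball. The problem is to join them across $S^{n-1}\times[0,1]$, and we regard it as a control problem for the Cauchy data on $S^{n-1}$. These data carry a density, Chern's boundary integrand, whose total is conserved. We show that the density can otherwise be redistributed at will (Theorem \ref{thm:flux}), in the spirit of Moser's theorem on volume forms \cite{Mo}. The idea of producing motions as limits of very large controls comes from geometric control theory, see for instance \cite{AS}. The two ends are treated with methods of Gromov \cite{Gr,EM} and of Nash and Moser \cite{Ha}.

The paper is arranged in the following way. Section 2 recalls the calculus of double forms. In Section 3 we introduce the Cauchy data, their flux and their evolution. Section 4 shows how to move the flux locally, and Section 5 contains the global controllability results. In Section 6 we build the two ends and complete the proof of Theorem \ref{thm:main}. Section 7 draws some consequences.

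\section{The Euler density}

We use double forms \cite{Ku,La}. These are sections of $\wedge^pT^*\otimes\wedge^qT^*$, multiplied factor by factor. Forms of types $(p,q)$ and $(p',q')$ commute up to the sign $(-1)^{pp'+qq'}$. All products and powers of tensors refer to this multiplication. Symmetric bilinear forms have type $(1,1)$. The curvature $R$ has type $(2,2)$, and $R=g^2/2$ on the unit sphere. For a covector $\mu$ we write $\hat\mu=\mu\otimes\mu$, so that $\hat\mu^2=0$.

On a Riemannian $k$-manifold, $\langle\omega\rangle$ denotes the value of a $(k,k)$-form on an orthonormal frame. A symmetric $(k-1,k-1)$-form $\omega$ defines a symmetric contravariant tensor $*\omega$ by $(*\omega)\cdot H=\langle\omega H\rangle$. Let $D$ and $\tD$ be the exterior covariant derivatives in the first and the second factor. Then
\[
DR=\tD R=0,\qquad D\tD u=\nabla^2u,\qquad \langle D\tD\omega\rangle=\dv\dv(*\omega).
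\]

\begin{definition}
The \textbf{Euler density} of a metric $g$ in dimension $n=2m$ is $\E(g)=\langle R^m\rangle\,dv_g$.
\end{definition}

Up to a positive constant this is the Gauss--Bonnet--Chern integrand. It is invariant under constant rescaling of $g$.

Let a metric vary with velocity $k$. Express the second factor of each double form in an orthonormal frame that moves by $\dot e_a=-\frac12k^\sharp e_a$. In this frame the variation of the curvature is
\begin{equation}\label{eq:var}
\dot R=-\tfrac12D\tD k .
\end{equation}
Hence the linearization of $\E$ at $g$ is
\begin{equation}\label{eq:lin}
L_gk=-\tfrac m2\,\dv\dv(P_gk)\,dv_g,\qquad P_gk=*(R^{m-1}k).
\end{equation}
We also need the conformal law
\begin{equation}\label{eq:conf}
R_{e^{2u}g}=e^{2u}(R-gA_u),\qquad A_u=\nabla^2u-du\otimes du+\tfrac12|du|^2g .
\end{equation}

Our manifolds carry real analytic structures, and we use freely that smooth tensors can be approximated by analytic ones. Unless we say otherwise, closeness refers to the $C^\infty$ topology.

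\section{Cauchy data and their flux}

From now on $d=n-1$, and $\Sigma$ is an analytic manifold diffeomorphic to $S^d$.

\begin{definition}
A \textbf{state} is a pair $(h,K)$ of a metric and a symmetric $2$-tensor on $\Sigma$. Put $\bar R=R_h-\frac12K^2$ and $E=E(h,K)=*\bar R^{m-1}$. The state is \textbf{regular} if $E\neq0$ at every point.
\end{definition}

Write $\bar R^{m-1}=\sum_{j=0}^{m-1}b_jK^{2j}R_h^{m-1-j}$, where $b_j=\binom{m-1}{j}(-\frac12)^j$, and set
\[
T=\sum_j\frac{b_j}{2j+1}\langle K^{2j+1}R_h^{m-1-j}\rangle,\qquad
\Psi=*\sum_j\frac{b_j}{2j-1}K^{2j}R_h^{m-1-j}.
\]
The density $\tau=T\,dv_h$ is Chern's boundary integrand. We call it the \emph{flux} of the state, and we call $\int_\Sigma\tau$ the \emph{total flux}. The derivative of $T$ with respect to $K$ is $E$.

The function $E(\mu,\mu)=E\cdot\hat\mu$ depends on $K$ only through its restriction to $\ker\mu$. Since $\hat\mu^2=0$,
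\begin{equation}\label{eq:affine}
T(h,K+b\hat\mu)=T(h,K)+b\,E(\mu,\mu).
\end{equation}

A metric $g=N^2dt^2+h_t$ on $\Sigma\times I$ defines a path of states, with $K=\dot h/2N$.

\begin{lemma}\label{lem:law}
Let $F=E\cdot(Kh^{-1}K)+(m-1)\langle DK\,\tD K\,\bar R^{m-2}\rangle$, where $Kh^{-1}K$ is the matrix product. Then
\begin{align}
\tfrac1mN\langle R_g^m\rangle&=NF-E\cdot(\dot K+\nabla^2N),\label{eq:pf}\\
\dot\tau+\tfrac1mN\langle R_g^m\rangle\,dv_h&=\dv\dv(N\Psi)\,dv_h .\label{eq:law}
\end{align}
\end{lemma}

\begin{proof}
Let $\theta=N\,dt$. In the moving frame of \eqref{eq:var}, the time derivative of $K$ is $\dot\kappa=\dot K-NKh^{-1}K$ and that of $R_h$ is $-D\tD(NK)$. The Gauss, Codazzi and Riccati equations give
\[
R_g=\bar R-N^{-1}\hat\theta\,(\dot\kappa+\nabla^2N)-(\theta\otimes1)\tD K-(1\otimes\theta)DK .
\]
Taking the $m$-th power yields \eqref{eq:pf}.

Now differentiate $\tau$ in the moving frame, add \eqref{eq:pf}, and use $(m-1-j)b_j=-2(j+1)b_{j+1}$. The terms in $\dot\kappa$ cancel. The left side of \eqref{eq:law} becomes $dv_h$ times
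\[
\sum_jb_j\Big\langle R_h^{m-1-j}\Big(\tfrac{2j}{2j-1}K^{2j-1}D\tD(NK)-K^{2j}\nabla^2N-2jNK^{2j-2}DK\,\tD K\Big)\Big\rangle .
\]
By the Leibniz rule,
\[
D\tD(NK^p)=pK^{p-1}D\tD(NK)-(p-1)K^p\nabla^2N-p(p-1)NK^{p-2}DK\,\tD K .
\]
So the inner bracket equals $\frac1{2j-1}D\tD(NK^{2j})$, and the Bianchi identity gives \eqref{eq:law}.
\end{proof}

If $K$ is given weight $1$, and $\nabla K$ and $R_h$ weight $2$, then $E$ and $\Psi$ have weight $n-2$ and $F$ has weight $n$.

By \eqref{eq:pf}, we obtain Euler-flat metrics by choosing \emph{controls} and solving
\begin{equation}\label{eq:S}
\dot h=2NK,\qquad \dot K=W+\frac{NF-E\cdot(W+\nabla^2N)}{E\cdot e}\;e .
\end{equation}
The controls are a function $N>0$ and symmetric tensors $W$ and $e$, with $E\cdot e\neq0$.

A \emph{collar} is an Euler-flat metric $N^2dt^2+h_t$ on $\Sigma\times[a,b]$ whose states are regular, and which is smooth in $t$ and holomorphic in $x$ on a complex neighborhood of $\Sigma$. Every collar solves \eqref{eq:S} for its own $N$, with $W=\dot K$ and $e=E^\flat$. By \eqref{eq:law}, the total flux is constant along a collar.

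\begin{definition}
An analytic regular state $s$ \textbf{leads into} a set $\mathcal U$ of states if every collar ending at $s$ can be prolonged to a collar ending in $\mathcal U$. For smooth regular states we write $s\Rightarrow s'$ if, for every neighborhood $\mathcal U'$ of $s'$, all analytic states close enough to $s$ lead into $\mathcal U'$.
\end{definition}

The relation $\Rightarrow$ is transitive, and the set of regular $s'$ with $s\Rightarrow s'$ is closed among regular states.

We solve \eqref{eq:S} with the following form of the Cauchy--Kovalevskaya theorem.

\begin{lemma}\label{lem:CK}
Fix the dimensions and constants $M_0,r>0$. There are $\rho,C,\delta_0>0$ with the following property. Let $\Phi(t,\xi,v,z)$ be smooth in $t\in[0,1]$, and holomorphic and bounded by $M_0$ for $|\xi|<\rho$, $|v|<r$, $|z|<r$. Suppose that $|\Phi(t,\xi,0,0)|\leq\delta\leq\delta_0$, and let $v_0(\xi)$ be holomorphic with $|v_0|\le\delta$. Then
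\[
\dot v=\Phi(t,\xi,v,\partial_\xi v),\qquad v(0)=v_0,
\]
has a unique holomorphic solution on $[0,1]\times\{|\xi|<1\}$, and $|v|\leq C\delta$.
\end{lemma}

\begin{proof}
The pair $(v,\partial_\xi v)$ satisfies a quasilinear system. The Cauchy--Kovalevskaya theorem for systems that are continuous in $t$ \cite{Ni} gives $t_1,\delta_1>0$, depending only on $M_0$ and $r$, such that for $\delta\leq\delta_1$ there is a unique solution for time $t_1$. It is bounded by $r$ on a polydisc whose radius is smaller by a fixed amount.

Replace $v_0$ by $\zeta v_0$, and $\Phi$ by $\Phi+(\zeta-1)\Phi(t,\xi,0,0)$, where $|\zeta|<\delta_1/\delta$. The solution is holomorphic in $\zeta$ and vanishes for $\zeta=0$. By the Schwarz lemma, $|v|\leq r\delta/\delta_1$. Now repeat the argument $\lceil1/t_1\rceil$ times.
\end{proof}

We apply the lemma in rescaled coordinates $\xi$ centered at the points of a complex neighborhood of $\Sigma$. The first $\xi$-derivatives of $h$ are included among the unknowns, so that \eqref{eq:S} has first order. By uniqueness, the local solutions patch together and are real on $\Sigma$.

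We shall also change controls without further comment. The vanishing of \eqref{eq:pf} is a linear condition on $(N,\dot K)$. So we can pass smoothly from one system \eqref{eq:S} to another through convex combinations of their right sides, during an arbitrarily short time. This changes the state arbitrarily little on any smaller complex neighborhood, and Lemma \ref{lem:CK} allows for such errors in the initial data.

\section{Local changes of the flux}

A \emph{level path} is a smooth path $(h,K_t)$ of regular states along which $h$ and the density $\tau$ are constant. Level paths can be followed by taking $N$ very small.

\begin{lemma}\label{lem:level}
If $(h,K_t)$, $t\in[0,1]$, is a level path, then $(h,K_0)\Rightarrow(h,K_1)$.

Suppose moreover that the incoming collar, the path, and some $e_t$ with $E\cdot e_t\neq0$ are holomorphic near the closure of a complex neighborhood $\Omega$. Then $(h,K_1)$ can be approximated uniformly on $\Omega$.
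\end{lemma}

\begin{proof}
Consider an analytic state near $(h,K_0)$. Approximate the path by an analytic one starting at that state, and restore the level by adding a multiple of $E^\flat$, using the implicit function theorem. This reduces the first claim to the second.

Take $N=\epsilon^2$, $W=\dot K_t$ and $e=e_t$. Write the unknown metric as $h+\epsilon^2w$, put $w_t=2\int_0^tK_s\,ds$, and use the coordinates $\xi=(x-x_0)/\epsilon$. The unknown is
\[
v=\big(w-w_t,\ \partial_\xi(w-w_t),\ K-K_t\big).
\]
When $v$ and $\partial_\xi v$ are small, the curvature of the metric stays close to $R_h$, and $\epsilon\nabla K$ is bounded. Since $F$ is quadratic in $\nabla K$, the right side of the system is bounded independently of $\epsilon$. At $v=0$ it is $O(\epsilon)$, because $E(h,K_t)\cdot\dot K_t=\dot T=0$. Lemma \ref{lem:CK} gives a solution with $v=O(\epsilon)$.
\end{proof}

In \eqref{eq:law} the flux moves at speed $N|K|^{n-2}$, while $h$ moves at speed $N|K|$. As $n\geq4$, a large $K$ therefore moves the flux and leaves $h$ almost fixed. The next lemma makes this precise.

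\begin{lemma}\label{lem:drift}
Let $(h,K)$ be regular. Let $\mu_1,\dots,\mu_{d-1},\mu$ be a coframe on an open set $U\subset\Sigma$, and let $Q=\sum\varepsilon_i\hat\mu_i$ with $\varepsilon_i=\pm1$. Assume that
\[
E(h,K+\lambda Q)(\mu,\mu)\neq0\quad\text{on $U$ for all }\lambda\geq0 .
\]
Put $\Psi_\infty=\frac{b_{m-1}}{n-3}*Q^{n-2}$. Then for every $\varphi\geq0$ in $C_c^\infty(U)$,
\[
(h,K)\Rightarrow(h,K+\beta\hat\mu),\qquad\text{where}\quad\beta\,E(\mu,\mu)=\dv\dv(\varphi\Psi_\infty).
\]
\end{lemma}

\begin{proof}
Put $\ell=1+\lambda$. The function $\ell^{2-n}E(h,K+\lambda Q)(\mu,\mu)$ extends to $\lambda=\infty$ with a nonzero value. So on compact subsets of $U$ the hypothesis is an open condition on $(h,K)$. Also, $\beta$ depends continuously on $(h,K)$. Hence we may assume that $(h,K)$ is analytic, and show that it leads into every neighborhood of $(h,K+\beta\hat\mu)$. Assume $\varphi\not\equiv0$, and choose $U'$ with $\supp\varphi\subset U'\Subset U$.

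\emph{Step 1: making $K$ large.} Choose a smooth $e_0$ with $E\cdot e_0\neq0$ on $\Sigma$ and $e_0=\pm\hat\mu$ near $\overline{U'}$. Extend the $\mu_i$ from a neighborhood of $\overline{U'}$ to $\Sigma$. Consider the following equation for $b$:
\[
\ell^{2-n}\big(T(h,K+\lambda Q+be_0)-T(h,K)\big)=0 .
\]
Since $Q$ has rank less than $d$, the bracket has degree at most $n-2$ in $\lambda$, so the equation makes sense at $\lambda=\infty$. By \eqref{eq:affine} it has a nondegenerate solution on the compact set
\[
X=(\Sigma\times\{0\})\cup(\overline{U'}\times[0,\infty]),
\]
and this solution vanishes at $\lambda=0$.

Replace the $\mu_i$ and $e_0$ by close analytic approximations, and let $Q'$ and $e$ be the resulting tensors. The rank of $Q'$ is still less than $d$. By the implicit function theorem we get a solution $b(x,\lambda)$ which is holomorphic on a complex neighborhood of $X$. There $\ell^{2-n}E\cdot e$ is bounded away from zero. On $X$, the function $b$ is bounded independently of the approximations.

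Choose an analytic function $f$ with $f>1$ on $\supp\varphi$ and $f<0$ outside $U'$. For large $A$, put
\[
\lambda=\lambda(x)=A^{f(x)},\qquad \sigma=c/\log A ,
\]
and let $\Sigma_\sigma$ be the complex $\sigma$-neighborhood of $\Sigma$. If $c$ is small, then $\arg\lambda$ is small on $\Sigma_\sigma$, and $(x,s\lambda(x))$ lies in the domain of $b$ for $s\in[0,1]$. Thus $K+s\lambda Q'+b(x,s\lambda)e$ is a level path, holomorphic on $\Sigma_\sigma$. Let $K_A$ be its endpoint. By Lemma \ref{lem:level} we can reach $(h,K_A)$ up to an arbitrarily small error on $\Sigma_{\sigma/2}$. On $\Sigma_\sigma$, the tensor $K_A/\ell$ is bounded and equals $Q'+O(1/|\ell|)$.

\emph{Step 2: moving the flux.} Embed $\Sigma$ analytically in a Euclidean space, and extend $\varphi$ to a nonnegative smooth function with compact support. Let $\varphi_A$ be its convolution with the Gaussian of width $\sigma$. Then $\varphi_A$ is entire, positive on $\Sigma$, and bounded on $\Sigma_\sigma$ uniformly in $A$. Also $\varphi_A\to\varphi$ on $\Sigma$. At a fixed distance from $\supp\varphi$ it is $O(e^{-c'\log^2A})$, and near $\supp\varphi$ we have $|\ell|\geq A$. Hence
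\begin{equation}\label{eq:tail}
|\varphi_A/\ell|\leq C/A\quad\text{on }\Sigma_\sigma .
\end{equation}

Solve \eqref{eq:S} with $N=\varphi_A\ell^{2-n}$, $W=0$ and $e$ as above. Note that $|N|\leq C/(A|\ell|)$, because $n\geq 4$. Let $(h_t,K_t)$ be the unknown. Take $\xi$ to be a fixed large multiple of $(x-x_0)/\sigma$, and put
\[
v=\sigma^{-2}\big(h_t-h,\ \partial_\xi(h_t-h),\ (K_t-K_A)/\ell\big).
\]
When $v$ and $\partial_\xi v$ are small, $R_{h_t}$ is close to $R_h$ and $K_t/\ell$ is close to $K_A/\ell$. The weights and Cauchy's estimates then give
\[
|E\cdot e|\geq|\ell|^{n-2}/C,\qquad|E|\leq C|\ell|^{n-2},\qquad|F|\leq C\sigma^{-2}|\ell|^n .
\]
Therefore $|\dot h_t|\leq C/A$ and $|\dot K_t/\ell|\leq C\sigma^{-2}/A$. The right side of the system for $v$ is thus $O(\sigma^{-4}/A)$. By Lemma \ref{lem:CK} there is a solution for $t\in[0,1]$ on $\Sigma_{\sigma/4}$, with $v=O(\sigma^{-4}/A)$.

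By \eqref{eq:tail} and the weight of $\Psi$,
\[
N\Psi(h_t,K_t)=\varphi_A\Psi_\infty'+O(\sigma^{-2}/A),
\]
where $\Psi'_\infty$ is formed with $Q'$. On $\Sigma$, each derivative costs only a factor $\log A$. Let $(\tilde h,\tilde K)$ be the final state and $\tilde\tau$ its flux. As $A\to\infty$, the above estimates and \eqref{eq:law} give, in $C^\infty$,
\[
\tilde h\to h,\qquad(\tilde K-K_A)/\ell\to0,\qquad\tilde\tau\to\tau+\dv\dv(\varphi\Psi'_\infty)\,dv_h .
\]

\emph{Step 3: returning.} Consider the segment $K+s(\tilde K-K)$, $s\in[0,1]$. Over $\overline{U'}$, its restriction to $\ker\mu$ differs from that of $K+s\lambda Q$ by at most $s\ell\eta\leq(1+s\lambda)\eta$. Here $\eta$ is as small as we wish if the approximations are good and $A$ is large. So $E(\mu,\mu)\neq0$ along the segment over $\overline{U'}$, also when it is computed with $\tilde h$. Outside $U'$, the segment shrinks to $K$ and $\tilde\tau\to\tau$.

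We can therefore add multiples of $e_0$ to turn the segment into a level path with metric $\tilde h$ and flux $\tilde\tau$. Over $\overline{U'}$ this follows from \eqref{eq:affine}, and elsewhere from the implicit function theorem. The path runs from $\tilde K$ to a tensor of the form $K+\tilde\beta e_0$, which is as close as we wish to $K+\beta\hat\mu$. Lemma \ref{lem:level} finishes the proof.
\end{proof}

The hypothesis of Lemma \ref{lem:drift} can always be reached locally along a level path.

\begin{proposition}\label{prop:local}
Let $(h,K_*)$ be regular and let $x\in\Sigma$. There are a neighborhood $U$ of $x$, a nowhere vanishing $1$-form $\mu$ on $U$, a sign $\varepsilon$ and a $C^0$-neighborhood $\mathcal N$ of $K_*$ with the following property. If $K\in\mathcal N$, if $\nu$ is a vector field on $U$ with $\mu(\nu)=1$, and if $0\leq\varphi\in C_c^\infty(U)$, then $E(\mu,\mu)\neq0$ on $U$ and
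\[
(h,K)\Rightarrow(h,K+\beta\hat\mu),\qquad\text{where}\quad\beta\,E(\mu,\mu)=\varepsilon\,\dv\dv(\varphi\,\nu\otimes\nu).
\]
\end{proposition}

\begin{proof}
Choose a coframe $\mu_1,\dots,\mu_{d-1},\mu$ with $E(\mu,\mu)\neq0$ at $x$. At $x$, the polynomial
\[
p(a)=E\Big(h,K_*+\sum a_i\hat\mu_i\Big)(\mu,\mu)
\]
is affine in each $a_i$, and the coefficient of $a_1\cdots a_{d-1}$ is nonzero. Take $L$ so large that $p\neq0$ at $(L+\lambda)(\pm1,\dots,\pm1)$ for all $\lambda\geq0$ and all choices of signs. Starting from $a=0$, move the coordinates one after another to $\varepsilon_iL$, choosing each sign $\varepsilon_i$ so that $|p|$ does not decrease. This gives a smooth path $a(s)$ along which $p\neq0$. The nonvanishing of $p$ along this path, and along the ray which continues it, persists on a neighborhood $U$ of $x$ and for $K$ in a neighborhood $\mathcal N$ of $K_*$.

Replacing $\mu_i$ by $\mu_i-\mu_i(\nu)\mu$ does not change $p$, so we may assume that $\mu_i(\nu)=0$. Then $\Psi_\infty$ is a nowhere vanishing multiple of $\nu\otimes\nu$, and its sign $\varepsilon$ does not depend on $\nu$.

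Let $\zeta\in C_c^\infty(U)$ take values in $[0,1]$ and equal $1$ near $\supp\varphi$. By \eqref{eq:affine}, the path $K+\sum a_i(s\zeta)\hat\mu_i$ becomes a level path after adding multiples of $\hat\mu$. Follow it by Lemma \ref{lem:level}, and apply Lemma \ref{lem:drift} at its endpoint, on the interior of $\{\zeta=1\}$. Then follow it backwards, with the multiples of $\hat\mu$ adjusted to the new flux.
\end{proof}

\section{Global changes of the Cauchy data}

We call a metric on $\Sigma$ \emph{admissible} if it is analytic and its Ricci tensor is invertible at some point, and hence on a dense set. This is an open condition among analytic metrics.

\begin{theorem}\label{thm:flux}
Let $h$ be admissible, and let $(h,K_0)$ and $(h,K_1)$ be joined by a path $(h,K_s)$ of regular states. If they have the same total flux, then $(h,K_0)\Rightarrow(h,K_1)$.
\end{theorem}

\begin{proof}
We first make the total flux constant along the path. Cover $[0,1]$ by finitely many intervals such that, for $s$ in each of them, $E(\mu,\mu)\neq0$ on some ball for some $\mu$. After shrinking, the balls are disjoint. By \eqref{eq:affine}, adding multiples of $\hat\mu$ supported in these balls changes the total flux at will and preserves regularity.

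By compactness and transitivity, it now suffices to treat two states that are $C^0$-close to a fixed regular state $(h,K_*)$ and have equal total flux. For a density $\tau$ that is $C^0$-close to the flux of $(h,K_*)$, let $K[\tau]=K_*+bE^\flat$ be the nearby tensor with flux $\tau$. Any $K$ that is $C^0$-close to $K_*$ and has flux $\tau$ is joined to $K[\tau]$ by a level path. So we must show that $(h,K[\tau_0])\Rightarrow(h,K[\tau_1])$ when $\int\tau_0=\int\tau_1$.

Cover $\Sigma$ by finitely many sets $U_j$ as in Proposition \ref{prop:local}, with signs $\varepsilon_j$. Let $\mathcal C$ be the convex cone generated by the densities $\varepsilon_j\dv\dv(\varphi\,\nu\otimes\nu)\,dv_h$ which appear there. For a $C^0$-small generator $\gamma$, that proposition and Lemma \ref{lem:level} give $(h,K[\tau])\Rightarrow(h,K[\tau+\gamma])$.

Suppose that $\gamma_1+\dots+\gamma_k$ approximates $\tau_1-\tau_0$. Apply the moves $\gamma_1/q,\dots,\gamma_k/q$ cyclically $q$ times. For large $q$, all the intermediate densities stay near the segment from $\tau_0$ to $\tau_1$. It therefore remains to prove that $\mathcal C$ is dense among the densities with integral zero.

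By the Hahn--Banach theorem, we must show that a distribution $u$ which is nonnegative on $\mathcal C$ is constant. The vectors outside $\ker\mu$ are dense, so $\varepsilon_j\nabla^2u$ is a positive semidefinite measure on $U_j$. Let $U_\pm$ be the union of the $U_j$ with $\varepsilon_j=\pm1$. On $U_+\cap U_-$ we have $\nabla^2u=0$. There $u$ is smooth and $\Ric(\nabla u)=0$, so $du=0$ by admissibility.

Choose a smooth function $\psi$ equal to $1$ near $\Sigma\smallsetminus U_-$ and to $-1$ near $\Sigma\smallsetminus U_+$. Then $\psi\Delta u=|\Delta u|$ as measures, and $d\psi$ is supported in $U_+\cap U_-$. Hence
\[
\int|\Delta u|=-\int\langle du,d\psi\rangle=0 ,
\]
and $u$ is constant.
\end{proof}

\subsection{Paths of regular states}

The function $E(\mu,\mu)$ is a polynomial in $K|_{\ker\mu}$. Its leading term is a nonzero multiple of the determinant, and its other terms are products of minors with components of $R_h$. So there is a number $c(h)=C_n(1+\sup|R_h|)^{1/2}$ such that $E(\mu,\mu)\neq0$ wherever $\mu\neq0$ and $K>c(h)h$ on $\ker\mu$.

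\begin{definition}
Let $\mu$ be a nowhere vanishing $1$-form. A state is \textbf{$\mu$-convex} if $K>c(h)h$ on $\ker\mu$. A state $(h,K)$ is \textbf{standard} if it is joined to $(h,2c(h)h)$ by a path of regular states with metric $h$.
\end{definition}

Being standard is an open condition, and $\mu$-convex states are standard. To see that standard states are abundant we need a dimension count.

\begin{lemma}\label{lem:codim}
In the space of algebraic curvature tensors on $\mathbb R^d$, the set $Z=\{R:R^{m-1}=0\}$ has codimension at least $d+2$.
\end{lemma}

\begin{proof}
Put $k=m-1$, so that $d=2k+1$, and complexify. Every component of the cone $Z$ contains $0$. So the codimension of $Z$ is at least the codimension of its intersection with any linear subspace, computed in that subspace. We take the subspace of tensors $gA$, with $A$ a complex symmetric matrix.

The equation $(gA)^k=0$ says that the Newton tensor $T_k(A)$ vanishes. Here $T_0=I$ and $T_{j}=\sigma_{j}I-AT_{j-1}$, with $\sigma_j$ the elementary symmetric functions of $A$. We have $\tr T_j=(d-j)\sigma_j$ and $\tr(AT_j)=(j+1)\sigma_{j+1}$. It follows that $\sigma_j=0$ for all $j\geq k$. So the characteristic polynomial of $A$ depends on $k-1$ parameters.

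The minimal polynomial of $A$ has degree at most $k$. By the Jordan form, its centralizer therefore has dimension at least $d^2/k$. The map $[\,\cdot\,,A]$ exchanges symmetric and skew matrices, and its two parts are adjoint up to sign. Hence the $O(d,\mathbb C)$-orbit of $A$ has dimension at most $\frac12(d^2-d^2/k)$. Similar complex symmetric matrices are orthogonally similar \cite[Ch.~XI]{Ga}, so each characteristic polynomial accounts for finitely many orbits. The codimension is thus at least
\[
\frac{d(d+1)}2-\frac12\Big(d^2-\frac{d^2}k\Big)-(k-1)=\frac32+\frac{d^2}{d-1}>d+2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:generic}
Let $(h,K)$ be regular. Let $h_p$ be a smooth finite-dimensional family of metrics with $h_0=h$, such that $p\mapsto R_{h_p}(x)$ is a submersion at $p=0$ for every $x$. Then for almost every small $p$, the state $(h_p,K)$ is standard and $\Ric(h_p)$ is invertible somewhere.
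\end{lemma}

\begin{proof}
Let $K_s$ be the segment from $K$ to $3c(h)h$. The set $\Sigma\times[0,1]$ has dimension $d+1$. By Lemma \ref{lem:codim} and Sard's theorem, for almost every small $p$ the tensor $R_{h_p}(x)-\frac12K_s^2(x)$ avoids $Z$ for all $(x,s)$. This gives the first claim. For the second, fix $x$ and use that $\det\Ric$ is a nonzero polynomial in the curvature.
\end{proof}

\subsection{Changing the metric}

\begin{proposition}\label{prop:metric}
Let $(h_1,K_1)$ be an analytic standard state with $h_1$ admissible, and let $h_2>h_1$ be an analytic metric. Then $(h_1,K_1)$ leads into the set of standard states whose metric lies in any prescribed neighborhood of $h_2$.
\end{proposition}

\begin{proof}
Put $G=h_2-h_1$. An orthogonal complex structure $J$ on $\mathbb R^n$ defines the unit vector field $Jx$ on $S^d$. The average of $Jx\otimes Jx$ over the $SO(n)$-conjugates of $J$ is invariant under the stabilizer of $x$, so it is $1/d$ times the round metric. Take a smooth path $J_t$ of conjugates which is nearly equidistributed, and transfer these fields by a bundle isometry to $(T\Sigma,G)$. After analytic approximation we obtain $G$-unit $1$-forms $\mu_t$, with $\int_0^1\hat\mu_t\,dt$ as close as we wish to $G/d$. The tensors
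\[
Q_t=\tfrac d{d-1}(G-\hat\mu_t)
\]
are semidefinite of rank $d-1$ and positive on $\ker\mu_t$. Their integral is close to $G$.

By \eqref{eq:affine}, there is a constant $\beta$ such that the $\mu_0$-convex state $(h_1,2c(h_1)h_1+\beta\hat\mu_0)$ has the same total flux as $(h_1,K_1)$. By Theorem \ref{thm:flux} we can therefore reach an analytic $\mu_0$-convex state $(h,K)$ with $h$ close to $h_1$.

Now follow the level path $K+aQ_0+b\hat\mu_0$, $a\in[0,A]$, with $b$ given by \eqref{eq:affine}. Both $T(h,K+aQ_0)$ and $E(\mu_0,\mu_0)$ have degree at most $n-2$ in $a$, and $(1+a)^{2-n}E(\mu_0,\mu_0)\neq0$ for $a\in[0,\infty]$. So on a complex neighborhood independent of $A$, this path is holomorphic and $b$ is bounded. By Lemma \ref{lem:level} we arrive at a state with $K/A=Q_0+O(1/A)$ on that neighborhood.

Next solve \eqref{eq:S} with $N=1/(2A)$, $W=A\dot Q_t$ and $e=\hat\mu_t$. In terms of $k=K/A$, the first equation is $\dot h=k$. With $\check R=A^{-2}R_h-\frac12k^2$ and $\check E=*\check R^{m-1}$, the second says that $\dot k-\dot Q_t$ is a multiple of $\hat\mu_t$ and that
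\[
2\check E\cdot\dot k=\check E\cdot(kh^{-1}k)+(m-1)A^{-2}\langle Dk\,\tD k\,\check R^{m-2}\rangle .
\]
Use the coordinates $\xi=A(x-x_0)$, and measure the unknowns from $h+\int_0^tQ_s\,ds$ and $Q_t$. The right side of the system is then bounded independently of $A$. Along this reference path, $\check E$ is a multiple of the cofactor matrix of $Q_t$, up to $O(A^{-2})$. That matrix annihilates $\dot Q_t$ and $Q_th^{-1}Q_t$, because $\det Q_t\equiv0$, and it does not annihilate $\hat\mu_t$. So Lemma \ref{lem:CK} applies with $\delta=O(1/A)$.

As $A\to\infty$, the final metric tends to $h+\int_0^1Q_t\,dt$, and $K/A$ tends to $Q_1$. The final state is $\mu_1$-convex for large $A$, and hence standard.
\end{proof}

\section{The two ends}

\subsection{The complement of a ball}

\begin{proposition}\label{prop:spine}
Let $M$ be closed and connected, with $\chi(M)=0$. There is a compact domain $M'\subset M$ with analytic boundary $\Sigma$, whose complement is a ball, and an analytic Euler-flat metric near $M'$. They can be chosen so that the state on $\Sigma$, taken with the outward normal, is standard and has an admissible metric.
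\end{proposition}

\begin{proof}
\emph{Step 1: an approximate solution.} Since $\chi(M)=0$, there are a metric $g_0$ and a unit $1$-form $\theta$ on $M$. The tensor $R_0=\frac12(g_0-\hat\theta)^2$ is the curvature tensor of $\mathbb R\times S^{n-1}$. It satisfies $R_0^m=0$, and $*(R_0^{m-1}g_0)$ is positive definite.

The complement of an open ball in $M$ can be isotoped into any neighborhood of a compact polyhedron $Y$ of positive codimension \cite[\S4.3]{EM}. The holonomic approximation theorem \cite[Theorem 3.1.1]{EM} says that, after a small isotopy of $Y$, any section of a jet bundle is $C^0$-close near $Y$ to the jet of a genuine section. So for each $\eta>0$ we get, after such an isotopy, a metric $g$ near $Y$ with
\[
|g-g_0|<\eta,\qquad|R_g-R_0|<\eta .
\]
We may take $g$ analytic. The tensor $S=*(R_g^{m-1}g)$ is positive definite, with bounds independent of small $\eta$. By \eqref{eq:conf}, $e^{2u}g$ is Euler-flat when
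\begin{equation}\label{eq:ell}
m\,S\cdot\nabla^2u=\langle R_g^m\rangle+q(u).
\end{equation}
Here $q$ is a polynomial in $(du,\nabla^2u)$ without constant or linear terms, and $\langle R_g^m\rangle=O(\eta)$.

\emph{Step 2: an exact solution.} Let $Y_\delta$ be the $\delta$-neighborhood of $Y$, and let $\Omega$ be a smooth domain between $Y_{2\delta}$ and $Y_{3\delta}$. We claim that, for $\delta$ small depending on $g$ and $Y$, the solution of
\[
S\cdot\nabla^2u=f,\qquad u|_{\partial\Omega}=0,
\]
satisfies $\sup|u|\leq C\delta^2\sup|f|$, with $C$ independent of $\eta$.

Each simplex $\alpha$ of $Y$ lies in a piece of hypersurface, with signed distance $r_\alpha$. Let $\zeta_\alpha$ be a cutoff equal to $1$ near $\alpha$. Choose $0\leq\omega\in C_c^\infty(\mathbb R)$ with $\omega''\leq-1$ on $[-3,3]$ and $\omega''\leq\kappa$ everywhere. Take $\kappa$ small, in terms of the number of simplices and the bounds on $S$. Then $w=\delta^2\sum\zeta_\alpha\,\omega(r_\alpha/\delta)$ satisfies $0\leq w\leq C\delta^2$ and $S\cdot\nabla^2w\leq-1/C$ on $\Omega$. The maximum principle proves the claim.

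Now use H\"older norms scaled to the length $\delta$, with $u$ weighted by $\delta^{-2}$. As $\delta\to0$, the coefficients become constant at this scale. By the interior Schauder estimates, the Dirichlet inverse is therefore bounded from $C^{0,1/2}$ functions supported in $Y_{3\delta/2}$ to $C^{2,1/2}(Y_{3\delta/2})$, independently of $\eta$. Multiply the right side of \eqref{eq:ell} by a cutoff at scale $\delta$, supported in $Y_{3\delta/2}$ and equal to $1$ on $Y_\delta$. For small $\eta$, the contraction principle gives a solution of norm $O(\eta)$.

This solution satisfies \eqref{eq:ell} on $Y_\delta$. Solutions of analytic elliptic equations are analytic, and they are so up to an analytic boundary carrying analytic Dirichlet data \cite{Mr}. Thus $e^{2u}g$, which we rename $g$, is analytic and Euler-flat on $Y_\delta$, and $S$ is still positive definite. Choose $M'$ inside $Y_\delta$. The state $(h,K)$ on $\Sigma$ is regular, since $E\cdot h$ is the value of $S$ on the unit conormal.

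\emph{Step 3: making the boundary generic.} Take a finite-dimensional family $g_p=g+\sum p_ik_i$ of analytic metrics whose restrictions $h_p$ to $\Sigma$ are as in Lemma \ref{lem:generic}. Solve
\[
\E(e^{2u}g_p)=0\ \text{ on }M',\qquad u|_\Sigma=0 .
\]
The linearization at $p=0$, $u=0$ is a multiple of $S\cdot\nabla^2$, which is invertible. So there is a solution for small $p$, and it extends analytically across $\Sigma$. Its boundary state is $(h_p,K_p)$, where $K_p\to K$ as $p\to0$. For small $p$, the segment from $K_p$ to $K$ consists of regular states. Lemma \ref{lem:generic} now gives the result.
\end{proof}

\subsection{The ball}

\begin{lemma}\label{lem:ball}
There is an Euler-flat metric $g_B$ on the closed ball $B$ such that $\Ric$ and the map $P_{g_B}$ of \eqref{eq:lin} are invertible at every point.
\end{lemma}

\begin{proof}
Let $R=gA$, where $A=\operatorname{diag}(a,0,1,\dots,1)$ and $a=-(m-1)/m$. Then $\langle R^m\rangle$ is a multiple of
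\[
\sigma_m(A)=a\tbinom{n-2}{m-1}+\tbinom{n-2}{m}=0 .
\]
The tensor $\Ric=(n-2)A+(\tr A)g$ is positive definite, since its least eigenvalue is $(m-1)/m$.

The form $\langle R^{m-1}kH\rangle$ is a multiple of the Hessian of $\sigma_{m+1}$ at $A$, which is
\[
\sum_{i\neq j}s_{ij}(k_{ii}H_{jj}-k_{ij}H_{ij}).
\]
Here $s_{ij}$ is $\sigma_{m-1}$ of the eigenvalues other than the $i$-th and the $j$-th. One finds
\[
s_{12}=\tbinom{n-2}{m-1},\quad s_{13}=\tbinom{n-3}{m-1},\quad s_{23}=\tfrac1m\tbinom{n-3}{m-1},\quad s_{34}=-\tfrac1{m(m-1)}\tbinom{n-4}{m-2}.
\]
So the off-diagonal part is nondegenerate. The diagonal part has eigenvalue $-s_{34}$ on the traceless vectors supported in the last $n-2$ entries. On the complementary three-dimensional space its determinant is
\[
s_{12}\big(2(n-2)s_{13}s_{23}-(n-3)s_{12}s_{34}\big)>0 .
\]
Hence $P$ is invertible. In particular $R^{m-1}\hat\theta\neq0$ for every $\theta\neq0$, so every hypersurface is regular.

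Take an analytic metric $dt^2+h_t$ with curvature $R$ at the origin. Solve \eqref{eq:S} locally with its Cauchy data and with $N=1$, $W=\dot K$, $e=E^\flat$. The solution has the same $2$-jet at the origin, because $R^m=0$. Now restrict it to a small ball.
\end{proof}

Any constant multiple of $g_B$ has the same properties. Identify $\partial B$ with $\Sigma$, and let $s_B=(h_B,K_B)$ be the state of $g_B$ for the inward normal. It is regular.

\begin{proposition}\label{prop:fill}
There is a neighborhood $\mathcal U$ of $s_B$ such that every collar which ends in $\mathcal U$, and has the same total flux as $s_B$, extends to a smooth Euler-flat metric on the union of the collar and $B$.
\end{proposition}

\begin{proof}
Let $C_0^\infty$ denote sections on $B$ that vanish to infinite order on $\partial B$. We first claim the following. If $g$ is close enough to $g_B$, and $\E(g)$ lies in $C_0^\infty$ and has integral zero, then $\E(g+k)=0$ for some $k\in C_0^\infty$.

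Let $f\in C_0^\infty$ be a density with integral zero. Bogovski\u{\i}'s operator \cite{Bo} is a right inverse of the divergence on such densities, bounded from $H^j_0$ to $H_0^{j+1}$ for every $j$. It gives $V\in C_0^\infty$ with $f=(\dv V)\,dv_g$. The Ricci identity yields
\[
\dv\dv\big(\tfrac12\mathcal L_Xg-(\dv X)g\big)=\dv(\Ric X)
\]
for every vector field $X$. Put $X=\Ric^{-1}V$. By \eqref{eq:lin}, the tensor
\[
k=-\tfrac2mP_g^{-1}\big(\tfrac12\mathcal L_Xg-(\dv X)g\big)
\]
lies in $C_0^\infty$ and solves $L_gk=f$. This is a smooth tame family of right inverses, for all $g$ near $g_B$.

Consider the map $(g,k)\mapsto(g,\E(g+k)-\E(g))$, with $k\in C_0^\infty$. By \eqref{eq:lin}, its second component is a density in $C_0^\infty$ with integral zero. These spaces are tame \cite[\S II.1.3]{Ha}, and the derivative of the map has a smooth tame family of right inverses. A smooth tame map with this property is locally surjective \cite[Theorem III.1.1.3]{Ha}. This proves the claim. The closeness required in it involves only some $C^r$ norm.

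Near $\partial B$ write $g_B=dt^2+h^B_t$, $t\geq0$. This metric solves \eqref{eq:S} with $N=1$, $W=\dot K^B_t$ and $e=E(s_B)^\flat$. Prolong the given collar for a very short time, ending at $t=0$, and switch to $N=1$ and to analytic controls whose $t$-jets of order $r$ at $t=0$ approximate these. By \eqref{eq:S}, the $t$-derivatives of $h_t$ at $t=0$, up to order $r$, depend continuously on the state and the controls. So they are close to those of $h_t^B$, if $\mathcal U$ is small.

By Borel's lemma, the collar extends to a smooth metric $g$ on $B$ which is $C^r$-close to $g_B$, has the form $dt^2+h_t$ near $\partial B$, and equals $g_B$ further inside. Then $\E(g)\in C_0^\infty$, since the collar is Euler-flat. Its integral is zero, by \eqref{eq:law} and the equality of the total fluxes. Now apply the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Assume that $\chi(M)=0$. Take $M'$ as in Proposition \ref{prop:spine}, with boundary state $(h_1,K_1)$, and write
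\[
M=M'\cup(\Sigma\times[0,1])\cup B .
\]
In Gaussian coordinates, the metric near $\partial M'$ is a collar ending at $(h_1,K_1)$. Rescale $g_B$ so that $h_B>h_1$, and let $\mathcal U$ be given by Proposition \ref{prop:fill}.

The states $(h_1,K_1)$ and $s_B$ have the same total flux. To see this, join the two Euler-flat metrics by any metric $dt^2+h_t$ on $\Sigma\times[0,1]$. By \eqref{eq:law}, the difference of the total fluxes is $\frac1m\int_M\E$. This vanishes by the Gauss--Bonnet--Chern theorem.

By Lemma \ref{lem:generic} and analytic approximation, there is an admissible metric $h_2$, as close as we wish to $h_B$, such that $(h_2,K_B)$ is standard. By Proposition \ref{prop:metric}, we can prolong the collar to end at a standard state $(h,K)$ with $h$ as close as we wish to $h_2$. Then $h$ is admissible and $(h,K_B)$ is standard.

The total flux of $(h,K)$ is still that of $s_B$. So there is a small constant $b$ such that $(h,K_B+bE(s_B)^\flat)$ has this total flux too. If $h_2$ and $h$ were chosen close enough, this state lies in $\mathcal U$. It is joined to $(h,K_B)$ by regular states, so it is standard. By Theorem \ref{thm:flux} we can prolong the collar again so that it ends in $\mathcal U$. Proposition \ref{prop:fill} then extends it over $B$.

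After identifying the whole collar with $\Sigma\times[0,1]$, we have a smooth Euler-flat metric on $M$. \qed

\section{Some consequences}

The Euler density is natural under diffeomorphisms and invariant under scaling. By Moser's theorem \cite{Mo}, two positive densities with the same integral on a closed connected manifold differ by a diffeomorphism. This gives the following.

\begin{corollary}
Let $M$ be closed, connected and even-dimensional, with $\chi(M)=0$. Then every smooth positive density on $M$ is the volume density of an Euler-flat metric.
\end{corollary}

In dimension four the theorem takes a familiar form.

\begin{corollary}
A closed connected $4$-manifold has Euler characteristic zero if and only if it carries a metric with
\[
|\mathrm{Rm}|^2-4|\Ric|^2+\mathrm{scal}^2\equiv0 .
\]
Some of these manifolds have positive simplicial volume.
\end{corollary}

\begin{proof}
The left side is a multiple of $\langle R^2\rangle$. For the last claim, let $X$ be a closed oriented hyperbolic $4$-manifold. Its signature is zero, so $\chi(X)$ is even. The connected sum of $X$ with $\chi(X)/2$ copies of $S^1\times S^3$ has Euler characteristic zero, and it maps onto $X$ with degree one.
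\end{proof}

A closed nonpositively curved $4$-manifold with $\chi=0$ is automatically Euler-flat, and this leads to strong restrictions on it \cite{CRW,SV}. Theorem \ref{thm:main} shows that the pointwise vanishing of the integrand, without a sign condition on the curvature, imposes no restriction on the manifold beyond $\chi=0$.

\end{document}
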